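\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{property}{Property}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\newcommand{\p}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{On the Maximal Time of Pluriclosed Flow\\ on K\"ahler Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a compact complex surface which admits a K\"ahler metric, and start pluriclosed flow from an arbitrary pluriclosed metric on $M$. If the initial metric is K\"ahler, a theorem of Tian and Zhang computes the maximal existence time from cohomology. Streets and Tian conjecture that the same formula holds for all pluriclosed initial metrics. We prove their conjecture for every such surface. In particular, the flow exists for all time on K3 surfaces and on minimal surfaces of general type.
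\end{abstract}

\section{How long does pluriclosed flow exist?}

A Hermitian metric is pluriclosed if its fundamental form satisfies $\p\pb\omega=0$. On a compact complex surface, every Hermitian metric is conformal to a pluriclosed one~\cite{Ga}. In~\cite{ST1}, Streets and Tian introduce a parabolic flow of such metrics which agrees with K\"ahler--Ricci flow on K\"ahler data. It is the basis of a program to geometrize complex surfaces (cf.~\cite{St3}).

For K\"ahler--Ricci flow, Tian and Zhang~\cite{TZ}, extending the work of Cao~\cite{Ca}, show that the solution is smooth as long as its cohomology class is K\"ahler. Under pluriclosed flow, the Aeppli class of the metric at time $t$ is $[\omega_0]-2\pi t\,c_1(M)$. Hence the flow cannot last beyond
\[
 \tau^*\triangleq\sup\{t\ge0\mid [\omega_0]-2\pi t\,c_1(M)\text{ contains a pluriclosed metric}\}.
\]
The basic existence problem of the subject is the following.

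\begin{conjecture}[Streets--Tian~\cite{ST2}]\label{conj}
On a compact complex manifold, pluriclosed flow exists smoothly on $[0,\tau^*)$.
\end{conjecture}

Streets~\cite{St1} proves long time existence when there is a background metric of nonpositive bisectional curvature. Garcia-Fernandez, Jordan and Streets~\cite{GJS} prove it on Bismut-flat manifolds and on minimal non-K\"ahler surfaces of nonnegative Kodaira dimension. Other results require generalized K\"ahler initial data, for example~\cite{St2}, \cite{ASU} and~\cite{AFSU}. By~\cite{St1} and~\cite{JS}, the conjecture reduces to a zeroth order estimate of the metric. The K\"ahler proof of this estimate uses a scalar potential, which a pluriclosed metric does not have. To our knowledge, the conjecture has remained open for general initial data even on $\mathbb{CP}^2$ and on K3 surfaces. We prove

\begin{theorem}\label{thm:1}
Let $M$ be a compact complex surface admitting a K\"ahler metric, and let $g_0$ be any pluriclosed metric on $M$. Then the maximal existence time of pluriclosed flow from $g_0$ equals $\tau^*$.
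\end{theorem}

Its geometric form is

\begin{theorem}\label{thm:2}
In the same setting, suppose the maximal existence time $T$ is finite. Then, as $t\to T$, either the volume of $M$ tends to zero or the area of some $(-1)$-curve tends to zero.
\end{theorem}

Our strategy resembles that of B.~Wang's extension theorem for Ricci flow~\cite{Wa}. There, a lower Ricci bound gives the scalar curvature a heat inequality with quadratic right side. A scale invariant space-time integral of the scalar curvature is small near the singular time. Perelman's noncollapsing and Moser iteration turn this smallness into a pointwise bound, which fails at points where the scalar curvature reaches a new maximum.

We work with $u=\tr_gh$, where $h$ is a fixed K\"ahler metric. This function scales like curvature and satisfies $(\p_t-\Delta)u\le Cu^2$. Our scale invariant integral is $\iint u\,d\nu\,dt$, with $\nu$ a conjugate heat flow, and a mean value inequality for $\nu$ takes the place of Moser iteration. Wang assumes his integral bound. We have to prove ours, namely that this integral is small compared with $\log\max u$.

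\begin{remark}
The estimates in Section 2 are known, see~\cite{St1}. Lemma~\ref{lem:scalar} is a complex form of the scalar curvature monotonicity of Streets~\cite{St4}, which builds on~\cite{Pe} and~\cite{OSW}. Buchdahl's criterion was applied to Hermitian flows in~\cite{ST2} and~\cite{TW}. The new steps are the use of this monotonicity in Lemma~\ref{lem:volume} and the two estimates of Section 5.
\end{remark}

\noindent{\bf Organization} Section 2 collects notation and known facts. In Section 3 we bound the volume form, together with the part of $\p_tg$ that has no potential. In Section 4 we control the gradient of conjugate heat flows. Section 5 estimates a late time slice from above and from below. Both theorems are proved in Section 6.

\section{Preliminary}

Throughout, $(M,h)$ is a compact connected K\"ahler surface. We identify a Hermitian tensor $A_{i\bar j}$ with the real form $\sqrt{-1}A_{i\bar j}dz^i\wedge d\bar z^j$. The forms of $g$ and $h$ are $\omega$ and $\omega_h$, and $d\mu=\omega^2/2$. For a function $v$, we write $\p\pb v$ for the tensor $v_{i\bar j}$. Put $\rho_g=-\p\pb\log\det g$.

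Traces and full tensor norms refer to $g$ unless indicated, and $\la\cdot,\cdot\ra$ is linear in the first slot. The Chern connection is $\nabla=\nabla'+\nabla''$, with $\Gamma_{ik}^p=g^{p\bar l}\p_ig_{k\bar l}$. For a $(1,0)$-form $\alpha$, define
\[
 (\cD\alpha)_{i\bar j}\triangleq\p_{\bar j}\alpha_i+\p_i\overline{\alpha_j},\qquad
 \dv\alpha\triangleq g^{k\bar l}\p_{\bar l}\alpha_k .
\]
Then $\cD\alpha$ is the $(1,1)$-part of an exact real form, and $\tr\cD\alpha=2\re\dv\alpha$. We also use
\[
 \Delta v=\tr\p\pb v,\qquad \Box=\p_t-\Delta,\qquad L=g^{k\bar l}\nabla_k\nabla_{\bar l}.
\]

The torsion is $H_{ik}^p=\Gamma_{ik}^p-\Gamma_{ki}^p$, with trace $\theta_i=H_{ik}^k$. On a surface we have $\p\omega=\theta\wedge\omega$, and a pluriclosed metric satisfies
\begin{equation}\label{eq:torsion}
 H_{ik}^p=\theta_i\delta_k^p-\theta_k\delta_i^p,\qquad |H|^2=2|\theta|^2,\qquad \dv\theta=-|\theta|^2 .
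\end{equation}
The last identity is the equation $\pb(\theta\wedge\omega)=0$. Pluriclosed flow has the two equivalent forms~\cite{ST1}
\begin{equation}\label{eq:flow}
 \p_tg=-\rho_g-\cD\theta=-S+|\theta|^2g,
\end{equation}
where $S_{i\bar j}=-g^{k\bar l}g_{p\bar j}\p_{\bar l}\Gamma_{ki}^p$. Let $\{g(t),\,0\le t<T\}$ be the maximal solution from $g_0$.

\begin{definition}
We set $u\triangleq\tr_gh$ and $F\triangleq\log(\det g/\det h)$. We let $f$ be the solution of
\[
 \Box f=|\theta|^2,\qquad f(\cdot,0)=0 .
\]
\end{definition}

For a $(q,0)$-form $\sigma$, possibly local and time dependent,
\begin{equation}\label{eq:bochner}
 \Box|\sigma|^2=2\re\la(\p_t-L)\sigma,\sigma\ra-|\nabla'\sigma|^2-|\nabla''\sigma|^2-q|\theta|^2|\sigma|^2 .
\end{equation}
Indeed, $g^{k\bar l}\nabla_{\bar l}\nabla_k\sigma-L\sigma$ is $S$ acting on each index of $\sigma$. This cancels the term with $S$ in the time derivative of the norm.

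\begin{property}\label{pr:schwarz}
There is a constant $C_0=C_0(h)>0$ such that $\Box\log u\le C_0u$.
\end{property}

\begin{proof}
Take holomorphic normal coordinates for $h$ at a point, and let $u_0=\sum_j|dz^j|^2$. By (\ref{eq:bochner}), $\Box u_0\le-\sum_j|\nabla'dz^j|^2$. Also $|\p u_0|^2\le u_0\sum_j|\nabla'dz^j|^2$. Hence $\Box\log u_0\le0$. At the center, $u$ and $u_0$ agree to first order in space and time, and $|\Delta u-\Delta u_0|\le C_0u^2$.
\end{proof}

By the $\p\pb$-lemma, there is a $(2,0)$-form $\beta_0$ with $\p\omega_0=\sqrt{-1}\,\pb\beta_0$. Put
\[
 \beta(t)\triangleq\beta_0-\int_0^t\p\theta\,ds .
\]
By (\ref{eq:flow}), $\p\omega=\sqrt{-1}\,\pb\beta$ at all times. In components, $\p_{\bar l}\beta_{ik}=g_{p\bar l}H_{ik}^p$.

\begin{property}\label{pr:beta}
We have $f\ge0$ and $|\beta|^2+2f\le\max_M|\beta_0|_{g_0}^2$.
\end{property}

\begin{proof}
By (\ref{eq:torsion}), $(L\beta)_{ik}=\nabla_k\theta_i-\nabla_i\theta_k$ and $H_{ik}^p\theta_p=0$. So $L\beta=-\p\theta=\p_t\beta$. Now (\ref{eq:bochner}) gives $\Box|\beta|^2\le-|H|^2=-2\Box f$, and the maximum principle applies.
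\end{proof}

The real Aeppli group consists of the real pluriclosed $(1,1)$-forms modulo the forms $\cD\alpha$. The $\p\pb$-lemma identifies it with $H^{1,1}(M,\mathbb R)$. We write
\[
 \kappa_t\triangleq[\omega_0]-2\pi t\,c_1(M)\in H^{1,1}(M,\mathbb R).
\]
The integral of a pluriclosed form over a curve, or against $\omega_h$, depends only on its class.

\begin{example}
On $\mathbb{CP}^2$, all lines have the same $g_0$-area $A$, and their area at time $t$ is $A-6\pi t$. Thus $\tau^*=A/6\pi$. Theorem~\ref{thm:1} says that torsion, however large, cannot produce a singularity before this time.
\end{example}

We quote two theorems. The first is Buchdahl's Nakai--Moishezon criterion~\cite{Bu1},~\cite{Bu2}.

\begin{theorem}\label{thm:buchdahl}
Let $\chi$ be a smooth real pluriclosed $(1,1)$-form on $M$. Suppose $\int_M\chi^2>0$, $\int_M\chi\wedge\omega_h>0$, and $\int_\Sigma\chi>0$ for every irreducible curve $\Sigma$ with $\Sigma^2<0$. Then $\chi+\p\pb v>0$ for some smooth real function $v$.
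\end{theorem}

The second is the higher regularity theorem for pluriclosed flow~\cite{St1},~\cite{JS}. The torsion potential of those papers is a constant multiple of $\beta$, up to a background form which is smooth on $M\times[0,T]$.

\begin{theorem}\label{thm:regularity}
Suppose a pluriclosed flow is defined on $[0,T)$ with $T<\tau^*$. If $\Lambda^{-1}h\le g\le\Lambda h$ and $|\beta|\le\Lambda$ on $M\times[0,T)$ for some constant $\Lambda$, then the flow extends smoothly past $T$.
\end{theorem}

\begin{property}\label{pr:class}
The class $\kappa_t$ is K\"ahler for $0\le t<\tau^*$. For $0\le t<T$,
\begin{equation}\label{eq:vol}
 C^{-1}\kappa_t^2\le\int_M\omega(t)^2\le\kappa_t^2 ,
\end{equation}
where $C$ is independent of $t$.
\end{property}

\begin{proof}
Let $\omega$ be any pluriclosed metric, with class $\kappa$. Write $\omega=\chi+(d\lambda)^{1,1}$, where $\chi$ is a closed real $(1,1)$-form and $\lambda$ is a real $1$-form. Since $\sigma\wedge\bar\sigma\ge0$ for every $(2,0)$-form $\sigma$,
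\[
 \kappa^2=\int_M(\chi+d\lambda)^2\ge\int_M\omega^2>0 .
\]
Moreover, $\kappa$ is positive on curves and on $[\omega_h]$. Applying Theorem~\ref{thm:buchdahl} to $\chi$, we see that $\kappa$ is K\"ahler. Together with the convexity of the K\"ahler cone, this proves the first claim and the upper bound.

For $\omega=\omega(t)$, the real form $\Omega=\omega-\sqrt{-1}\beta+\sqrt{-1}\bar\beta$ is closed. Hence $\Omega-\chi-d\lambda$ is a closed form $\sigma+\bar\sigma$ with $\sigma$ of type $(2,0)$, and
\[
 \kappa_t^2\le\int_M(\chi+\sigma+\bar\sigma)^2=\int_M\Omega^2=\int_M\big(1+\tfrac12|\beta|^2\big)\omega^2 .
\]
Property~\ref{pr:beta} gives the lower bound.
\end{proof}

From now on we assume $T<\infty$. The letter $C$ denotes constants depending only on $M,h,g_0,\beta_0$ and $T$.

\section{Volume Form Control}

\begin{definition}
For a smooth real function $\phi$ on space-time, define
\[
 \eta_\phi\triangleq\p\phi-\theta,\qquad P_\phi\triangleq-\rho_g-2\p\pb\phi,\qquad
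 \cR_\phi\triangleq-\tr P_\phi-|\eta_\phi|^2 .
\]
\end{definition}

Each choice of $\phi$ splits the flow equation as
\begin{equation}\label{eq:split}
 \p_tg=P_\phi+\cD\eta_\phi .
\end{equation}
The function $\cR_\phi$ is a weighted scalar curvature. We need the exact form of its evolution, so we give the calculation.

\begin{lemma}\label{lem:scalar}
Write $\eta=\eta_\phi$, $P=P_\phi$ and $E=\Box\phi-|\theta|^2$. Let
\[
 B_{p\bar k}=\p_p\overline{\eta_k},\qquad Z_{p\bar k}=\la\eta,\theta\ra g_{p\bar k}-\eta_p\overline{\theta_k}.
\]
Then
\begin{equation}\label{eq:scalar}
 \Box\cR_\phi=|P+B-Z|^2+|\nabla'\eta|^2+2\Delta E-2\re\la\p E,\eta\ra .
\end{equation}
\end{lemma}

\begin{proof}
For a tensor $A_{p\bar l}$, put $H(A)_i=g^{k\bar l}H_{ik}^pA_{p\bar l}$. From (\ref{eq:torsion}),
\begin{equation}\label{eq:Z}
 \la H(A),\eta\ra=\la A,Z\ra,\qquad |Z|^2=|\theta|^2|\eta|^2,\qquad \tr Z=\la\eta,\theta\ra .
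\end{equation}
For a $(0,1)$-form $b$ we have $\nabla_k\nabla_ib_{\bar l}=\p_k\p_ib_{\bar l}-\Gamma_{ki}^p\p_pb_{\bar l}$. Therefore
\begin{equation}\label{eq:commute}
 g^{k\bar l}\nabla_k\nabla_ib_{\bar l}=\p_i(g^{k\bar l}\p_kb_{\bar l})+H(\p b)_i .
\end{equation}

In a fixed holomorphic chart, let
\[
 \xi_i=\Gamma_{ki}^k-\tfrac12\p_i\log\det g=\tfrac12\p_i\log\det g-\theta_i .
\]
Then $\p_tg=\cD\xi$, and $\dv\xi$ is real by (\ref{eq:torsion}). Using $\p_t\Gamma_{ki}^p=g^{p\bar l}\nabla_k\p_tg_{i\bar l}$ and (\ref{eq:commute}) with $b=\bar\xi$, we get
\[
 \p_t\xi_i=g^{k\bar l}\nabla_k(\cD\xi)_{i\bar l}-\p_i\dv\xi=(L\xi)_i+H(\p\bar\xi)_i .
\]
Next let $w=\frac12\log\det g-\phi$. The trace of (\ref{eq:flow}) gives $\Box w=-E$. By (\ref{eq:commute}) with $b=\pb w$,
\[
 (\p_t-L)\p w=-\p E-H(\p\pb w).
\]
Since $\eta=\xi-\p w$ and $P=2\p\pb w$, subtraction yields
\[
 (\p_t-L)\eta=H(P+B)+\p E .
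\]
Hence, by (\ref{eq:bochner}) and (\ref{eq:Z}),
\[
 \Box|\eta|^2=2\re\la P+B,Z\ra+2\re\la\p E,\eta\ra-|\nabla'\eta|^2-|B|^2-|Z|^2 .
\]
Finally, $\tr P=2\Delta w$, so (\ref{eq:split}) gives
\[
 \Box\tr P=-\la\p_tg,P\ra-2\Delta E=-|P|^2-2\re\la B,P\ra-2\Delta E .
\]
Adding the last two equations and changing the sign, we obtain (\ref{eq:scalar}).
\end{proof}

We first take $\phi=f$. Define $W\triangleq F-2f$. The trace of (\ref{eq:flow}) shows that
\begin{equation}\label{eq:W}
 P_f=-\rho_h+\p\pb W,\qquad \p_tW=\tr P_f,\qquad \Box W=-\tr\rho_h .
\end{equation}

\begin{lemma}\label{lem:volume}
On $M\times[0,T)$ we have
\begin{equation}\label{eq:upper}
 \cR_f\ge-C,\qquad \p_tW\le C,\qquad F\le C,\qquad |\beta|_h\le C .
\end{equation}
Moreover, for every $(x,t)$,
\begin{equation}\label{eq:action}
 \int_0^t|\eta_f(x,s)|_{g(s)}^2\,ds\le C+2\log u(x,t).
\end{equation}
\end{lemma}

\begin{proof}
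For $\phi=f$ we have $E=0$. So $\Box\cR_f\ge0$, and $\cR_f\ge-C$ by the maximum principle. By (\ref{eq:W}), this reads
\[
 \p_tW+|\eta_f|^2\le C .
\]
Integrate in time at the fixed point $x$. Since $f$ is bounded,
\[
 F(x,t)+\int_0^t|\eta_f(x,s)|^2_{g(s)}\,ds\le C .
\]
This bounds $F$ from above. It also gives (\ref{eq:action}), because $e^{-F}\le u^2$. Lastly, $\beta$ is a section of the canonical bundle, so $|\beta|_h^2=e^F|\beta|^2\le C$.
\end{proof}

\section{Conjugate Heat Flow Control}

\begin{definition}
Fix $t<T$. A conjugate heat flow on $[0,t]$ is a family of probability measures $d\nu_s=p(\cdot,s)\,d\mu_{g(s)}$, with $p$ smooth and positive on $M\times[0,t]$, such that
\begin{equation}\label{eq:duality}
 \frac d{ds}\int_Mv\,d\nu_s=\int_M\Box v\,d\nu_s
\end{equation}
for every smooth function $v$ on $M\times[0,t]$. We define
\[
 \zeta\triangleq\p\log p+\theta,\qquad I(s)\triangleq\int_M|\zeta|^2d\nu_s .
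\]
\end{definition}

Condition (\ref{eq:duality}) is a linear backward parabolic equation for $p$ which preserves mass and positivity. So any smooth positive probability measure $\nu_t$ determines a conjugate heat flow. Stokes' theorem applied to $p\,\alpha\wedge\omega$ gives, for every $(1,0)$-form $\alpha$,
\begin{equation}\label{eq:parts}
 \int_M\dv\alpha\,d\nu_s=-\int_M\la\alpha,\zeta\ra\,d\nu_s .
\end{equation}

The next lemma follows Perelman's argument for the upper bound of his $\cF$-functional~\cite{Pe}. Its constants do not depend on $t$ or $\nu_t$.

\begin{lemma}\label{lem:fisher}
For every conjugate heat flow on $[0,t]$ and all $0\le a<b<t$,
\begin{align}
 \int_a^bI(s)\,ds&\le C+C\log\frac T{t-b},\label{eq:fisher1}\\
 \int_a^t\sqrt{t-s}\,I(s)\,ds&\le C\sqrt{t-a}.\label{eq:fisher2}
\end{align}
\end{lemma}

\begin{proof}
Let $\Theta(s)=\int_M|\theta|^2d\nu_s$. Apply (\ref{eq:duality}) to $f$ and to $f^2$. Since $f$ is bounded and $\Box f^2=2f|\theta|^2-2|\p f|^2$, we get
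\begin{equation}\label{eq:kato}
 \int_0^t\Theta\,ds\le C,\qquad \int_0^t\!\int_M|\eta_f|^2d\nu_s\,ds\le C .
\end{equation}

Now use Lemma~\ref{lem:scalar} with $\phi=-\log p$, so that $\eta_\phi=-\zeta$. Set $\cF(s)=\int_M\cR_\phi\,d\nu_s$. By (\ref{eq:parts}), the two terms of (\ref{eq:scalar}) which contain $E$ cancel after integration. By (\ref{eq:parts}), (\ref{eq:Z}) and (\ref{eq:torsion}),
\[
 \int_M\tr B\,d\nu_s=I,\qquad \int_M\tr Z\,d\nu_s=-\Theta .
\]
Thus $\int_M\tr(P+B-Z)\,d\nu_s=\Theta-\cF$, and the Cauchy--Schwarz inequality gives
\[
 \cF'\ge\int_M|P+B-Z|^2d\nu_s\ge\tfrac12(\cF-\Theta)^2 .
\]
With $\tau=t-s$, it follows that
\[
 \frac d{ds}(\tau^2\cF)\ge\tfrac12\tau^2(\cF-\Theta)^2-2\tau(\cF-\Theta)-2\tau\Theta\ge-2-2\tau\Theta .
\]
Integrating from $s$ to $t$ and using (\ref{eq:kato}), we obtain $\cF(s)\le C/(t-s)$.

Let $v=f-\phi$. From the definition of $\cR$,
\[
 \cR_f-\cR_\phi=2\Delta v+2\re\la\p v,\zeta\ra-|\p v|^2 .
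\]
By (\ref{eq:parts}) and (\ref{eq:upper}),
\[
 \int_M|\p v|^2d\nu_s=\cF(s)-\int_M\cR_f\,d\nu_s\le\frac C{t-s}.
\]
Since $\zeta=\p v-\eta_f$, we conclude that
\[
 I(s)\le\frac C{t-s}+2\int_M|\eta_f|^2d\nu_s .
\]
Both inequalities now follow from (\ref{eq:kato}).
\end{proof}

\section{Two Estimates of a Late Time Slice}

We want to bound the space-time integral of $u=\tr_gh$. We first bound the same integral with $h$ replaced by the final metric $g(t)$.

\begin{lemma}\label{lem:final}
Suppose $0\le a<t<T$, $m\ge1$ and $\max_Mu(\cdot,t)\le e^m$. Then every conjugate heat flow on $[0,t]$ satisfies
\[
 \int_a^t\!\int_M\tr_{g(r)}g(t)\,d\nu_r\,dr\le C+C(t-a)\,m .
\]
\end{lemma}

\begin{proof}
For $a\le s\le t$, define
\begin{align*}
 V(s)&\triangleq\int_a^s\!\int_M\tr_{g(r)}g(s)\,d\nu_r\,dr,\\
 J(s)&\triangleq\int_a^s\!\int_M|\eta_f(s)|^2_{g(s)}\,|\zeta(r)|^2_{g(r)}\,d\nu_r\,dr .
\end{align*}
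By (\ref{eq:split}),
\[
 V'(s)=2+\int_a^s\!\int_M\tr_{g(r)}P_f(s)\,d\nu_r\,dr+\int_a^s\!\int_M\tr_{g(r)}\cD\eta_f(s)\,d\nu_r\,dr .
\]

Fix $s$ and put $v(\cdot,r)=W(\cdot,r)-W(\cdot,s)$. By (\ref{eq:W}), $\Box v=\tr_{g(r)}P_f(s)$ at time $r$. So by (\ref{eq:duality}) and (\ref{eq:upper}), the first double integral equals
\[
 \int_M\big(W(\cdot,s)-W(\cdot,a)\big)\,d\nu_a\le C .
\]
For the second one, note that $\cD$ does not depend on the metric. We may therefore apply (\ref{eq:parts}) at time $r$ to $\alpha=\eta_f(s)$. Since
\[
 |\alpha|^2_{g(r)}\le|\alpha|^2_{g(s)}\tr_{g(r)}g(s),
\]
the second double integral is at most $2\sqrt{V(s)J(s)}$. Hence $V'\le C+2\sqrt{VJ}$. As $V(a)=0$, this gives
\begin{equation}\label{eq:V}
 \sqrt{1+V(t)}\le C+\int_a^t\sqrt{J(s)}\,ds .
\end{equation}

In the definition of $J$ we have $r\le s$, so $\sqrt{t-s}\le\sqrt{t-r}$. By Fubini's theorem, (\ref{eq:action}) and (\ref{eq:fisher2}),
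\begin{align*}
 \int_a^t\sqrt{t-s}\,J(s)\,ds
 &\le\int_a^t\sqrt{t-r}\int_M\Big(\int_r^t|\eta_f(s)|_{g(s)}^2ds\Big)|\zeta(r)|_{g(r)}^2\,d\nu_r\,dr\\
 &\le Cm\int_a^t\sqrt{t-r}\,I(r)\,dr\le Cm\sqrt{t-a}.
\end{align*}
Consequently,
\[
 \Big(\int_a^t\sqrt J\,ds\Big)^2\le\int_a^t\frac{ds}{\sqrt{t-s}}\cdot\int_a^t\sqrt{t-s}\,J\,ds\le C(t-a)\,m .
\]
Inserting this into (\ref{eq:V}) proves the lemma.
\end{proof}

Next we compare a late time slice with $h$. This is where the cohomological hypothesis enters the estimates.

\begin{lemma}\label{lem:positive}
Suppose $T<\tau^*$. There is a constant $c>0$ with the following property. For every sequence $t_k\nearrow T$ and every $\epsilon>0$, there are a subsequence, smooth real functions $\psi_k$, smooth $(1,0)$-forms $\gamma_k$, and a constant $C'$ independent of $k$, such that
\begin{equation}\label{eq:positive}
 g(t_k)\ge c\,h+\p\pb\psi_k+\cD\gamma_k,
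\end{equation}
and
\[
 |\gamma_k|_h\le\epsilon,\qquad \psi_k\le C',\qquad \int_M|\psi_k|\,d\mu_h\le C' .
\]
\end{lemma}

\begin{proof}
By Property~\ref{pr:class}, the classes $\kappa_t$, $0\le t\le T$, form a compact subset of the K\"ahler cone. In particular, $\int_M\omega(t)^2\ge C^{-1}$ by (\ref{eq:vol}). Choose $c>0$ so small that, for all $t<T$, the class $\kappa_t-2c[\omega_h]$ is K\"ahler and
\[
 \int_M(\omega(t)-2c\,\omega_h)^2\ge C^{-1}-4c\,\kappa_t\cdot[\omega_h]>0 .
\]
By Theorem~\ref{thm:buchdahl}, for each $t<T$ there is a smooth function $v_t$ with
\begin{equation}\label{eq:vt}
 g(t)+\p\pb v_t\ge2c\,h .
\end{equation}
We have no uniform bound on $v_t$, so we will use it at a single time.

Let $\alpha_t=\int_0^t(\frac12\p F-\theta)\,ds$. Integration of (\ref{eq:flow}) gives
\[
 g(t)=g_0-t\rho_h+\cD\alpha_t,\qquad \p\alpha_t=\beta(t)-\beta_0 .
\]
Let $G$ be the Green operator of the $\p$-Laplacian of $h$. By Hodge theory, $\alpha_t$ is the sum of a harmonic form, a $\p$-exact form, and $\lambda_t\triangleq\p_h^*G\,\p\alpha_t$. The harmonic part is holomorphic because $h$ is K\"ahler, so $\cD$ annihilates it. Also $\cD\p w=\p\pb(2\re w)$ for a complex function $w$. Therefore
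\begin{equation}\label{eq:hodge}
 g(t)=g_0-t\rho_h+\p\pb\varphi_t+\cD\lambda_t
\end{equation}
for a real function $\varphi_t$ with $\int_M\varphi_t\,d\mu_h=0$. By the elliptic $L^p$ estimate and (\ref{eq:upper}),
\begin{equation}\label{eq:W15}
 \|\lambda_t\|_{W^{1,5}(h)}\le C\|\beta(t)-\beta_0\|_{L^5(h)}\le C .
\end{equation}

Take the $h$-trace of (\ref{eq:hodge}). Since $g(t)>0$,
\[
 -\Delta_h\varphi_t\le\tr_h(g_0-t\rho_h+\cD\lambda_t),
\]
and the right side is bounded in $L^5(h)$. Normalize the Green function of $\Delta_h$ to be nonnegative. Its pole has order $2$ in real dimension $4$, so it is bounded in $L^{5/4}(h)$, uniformly in the pole. Green's formula gives $\varphi_t\le C$. As $\varphi_t$ has mean zero, we also get $\int_M|\varphi_t|\,d\mu_h\le C$.

The embedding $W^{1,5}\subset C^0$ is compact. By (\ref{eq:W15}), we can pass to a subsequence along which $\lambda_{t_k}$ converges uniformly. Fix a term $s$ of this subsequence, so late that all later terms satisfy
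\[
 |\lambda_{t_k}-\lambda_s|_h\le\epsilon,\qquad (t_k-s)\rho_h\le c\,h .
\]
Discard the earlier terms, and put
\[
 \gamma_k=\lambda_{t_k}-\lambda_s,\qquad \psi_k=\varphi_{t_k}-\varphi_s-v_s .
\]
By (\ref{eq:hodge}),
\[
 g(t_k)=\big(g(s)+\p\pb v_s\big)-(t_k-s)\rho_h+\p\pb\psi_k+\cD\gamma_k .
\]
Now (\ref{eq:positive}) follows from (\ref{eq:vt}). The bounds on $\psi_k$ hold because $\varphi_s+v_s$ is a fixed smooth function.
\end{proof}

\section{Proof of Theorems~\ref{thm:1} and~\ref{thm:2}}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
We know $T\le\tau^*$. Suppose that $T<\tau^*$; in particular, $T$ is finite.

If $u$ were bounded, then $g$ would be bounded below by a positive multiple of $h$. The bound $F\le C$ would then bound $g$ from above. By Property~\ref{pr:beta} and Theorem~\ref{thm:regularity}, the flow would extend past $T$. So $u$ is unbounded, and there are times $t_k\nearrow T$ such that
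\[
 e^{m_k}\triangleq\max_Mu(\cdot,t_k)=\max_{M\times[0,t_k]}u,\qquad m_k\to\infty .
\]
Choose a conjugate heat flow $\nu^k$ on $[0,t_k]$ whose final measure is so concentrated near a maximum point of $u(\cdot,t_k)$ that
\[
 \int_M\log u\,d\nu^k_{t_k}\ge m_k-1 .
\]

Fix $0<\epsilon<\min\{1,T\}$ and pass to the subsequence given by Lemma~\ref{lem:positive}. Below, $C_\epsilon$ denotes constants which may depend on $\epsilon$ and on this subsequence, but not on $k$. The constants $C$, $C_0$ and $c$ depend on none of these. Put
\[
 a\triangleq T-\epsilon,\qquad b_k\triangleq t_k-e^{-m_k},\qquad
 X_k\triangleq\int_a^{b_k}\!\int_Mu\,d\nu_r^k\,dr .
\]
We only consider $k$ so large that $m_k\ge1$ and $b_k>T-\epsilon/2$.

The interval $[b_k,t_k]$ contributes at most $1$ to the space-time integral of $u$. Therefore Property~\ref{pr:schwarz} and (\ref{eq:duality}) give the mean value inequality
\begin{equation}\label{eq:mean}
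 m_k-1\le\max_M\log u(\cdot,a)+C_0(X_k+1).
\end{equation}

To estimate $X_k$, take the $g(r)$-trace of (\ref{eq:positive}) and integrate against $d\nu_r^k\,dr$:
\begin{equation}\label{eq:three}
 cX_k\le\int_a^{b_k}\!\int_M\Big(\tr_{g(r)}g(t_k)-\Delta_{g(r)}\psi_k-\tr_{g(r)}\cD\gamma_k\Big)d\nu_r^k\,dr .
\end{equation}
By Lemma~\ref{lem:final}, the first term contributes at most $C+C\epsilon m_k$.

Since $\psi_k$ does not depend on time, (\ref{eq:duality}) shows that the second term contributes
\[
 \int_M\psi_k\,d\nu^k_{b_k}-\int_M\psi_k\,d\nu^k_a .
\]
On $M\times[a,T-\epsilon/2]$, the densities of all the $\nu^k$ are positive solutions, of mass one, of the same backward parabolic equation with smooth coefficients. The standard $L^1$ to $L^\infty$ estimate gives $d\nu_a^k\le C_\epsilon\,d\mu_h$. Using the upper bound of $\psi_k$ at time $b_k$ and its $L^1$ bound at time $a$, we see that this contribution is at most $C_\epsilon$.

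For the third term we use (\ref{eq:parts}) and the inequality $|\gamma_k|_g^2\le u|\gamma_k|_h^2\le\epsilon^2u$. By (\ref{eq:fisher1}), $\int_a^{b_k}I\,dr\le Cm_k$. So this term contributes at most
\[
 2\epsilon\sqrt{X_k\cdot Cm_k}\le\frac c2X_k+C\epsilon^2m_k .
\]

Putting the three bounds into (\ref{eq:three}), we obtain $X_k\le C\epsilon m_k+C_\epsilon$. Then (\ref{eq:mean}) yields
\[
 m_k\le C\epsilon\,m_k+C_\epsilon .
\]
Divide by $m_k$ and let $k\to\infty$ along the subsequence. We get $1\le C\epsilon$ with $C$ independent of $\epsilon$, which is false for small $\epsilon$. Hence $T=\tau^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
By Theorem~\ref{thm:1}, $T=\tau^*$. So $\kappa_T$ is a limit of K\"ahler classes. It is not K\"ahler, since the K\"ahler cone is open. If $\kappa_T^2=0$, the volume tends to zero by (\ref{eq:vol}).

Suppose $\kappa_T^2>0$. Then $\kappa_T\cdot[\omega_h]>0$ by the Hodge index theorem. Applying Theorem~\ref{thm:buchdahl} to a closed representative of $\kappa_T$, we find an irreducible curve $\Sigma$ with $\Sigma^2<0$ and $\kappa_T\cdot\Sigma=0$. Its area $\kappa_t\cdot\Sigma$ tends to zero, which forces $c_1(M)\cdot\Sigma>0$. By adjunction, $\Sigma$ is a $(-1)$-curve.
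\end{proof}

On a minimal K\"ahler surface of nonnegative Kodaira dimension, the canonical bundle is nef. Then $\kappa_t$ is K\"ahler for all $t\ge0$, and we get the following.

\begin{corollary}
On a minimal compact K\"ahler surface of nonnegative Kodaira dimension, pluriclosed flow exists on $[0,\infty)$ for every pluriclosed initial metric.
\end{corollary}

Together with the non-Kähler case in~\cite{GJS}, this gives long time existence on every minimal compact complex surface of nonnegative Kodaira dimension.

\begin{remark}
We have not proved Conjecture~\ref{conj} in higher dimensions or on non-K\"ahler surfaces. Dimension two is essential in Lemma~\ref{lem:positive}, through Buchdahl's theorem and the identity $|\beta|_h^2=e^F|\beta|^2$. The K\"ahler background supplies the form $\beta$, and with it the bound on $f$.
\end{remark}

Lemma~\ref{lem:scalar} holds on every compact complex surface, but no form $\beta$ exists on a surface of class VII. Does $f$ still stay bounded there when $T<\tau^*$?

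\end{document}
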